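\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\ms}{ss}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\begin{document}

\title[Decompositions of tight contact manifolds]{Unique decomposition of tight contact manifolds:\\ families and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
F.~Ding and H.~Geiges proved that the prime summands of a tight contact $3$-manifold are determined up to contactomorphism. We show that they are determined up to isotopy, and in families. In every odd dimension $\geq 7$, by contrast, even Kneser finiteness fails: the sphere carries infinitely many tight contact structures that are unchanged by taking the connected sum with themselves.
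\end{abstract}

\maketitle

\section{Introduction}
Throughout, contact structures are cooriented, contactomorphisms preserve the coorientation, and {\bf tight} means not overtwisted in the sense of~\cite{BEM}. We call a closed, connected contact manifold {\bf non-trivial} if it is not the standard sphere. It is {\bf prime} if, in addition, it is not a contact connected sum of two non-trivial ones. H.~Kneser~\cite{Kn} bounded the number of non-trivial summands of a $3$-manifold, and J.~Milnor~\cite{Mi} proved the uniqueness of its prime summands. For tight contact $3$-manifolds, prime decompositions exist by V.~Colin~\cite{Co}, and F.~Ding and H.~Geiges~\cite{DG} proved that the summands are unique up to order and contactomorphism.

This note takes up two ways of extending their theorem. The first is to allow parameters. Theorem~\ref{thm:families} says that the summands of a family of tight contact structures are unique up to homotopy of families, under a diffeomorphism that does not depend on the family. Colin's theorem has a parametric version for a fixed system of spheres~\cite{FM}, see also~\cite{FMP}; our concern is the comparison of different systems. The smooth counterpart is the splitting map of~\cite{BBS}.

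The second is to allow all dimensions. It is known that Colin's splitting theorem~\cite{GNW} and cancellation~\cite{Cou} then fail, in examples that make use of the topology of the underlying manifolds. One might still hope for unique decomposition on spheres, or at least for Kneser finiteness, that is, a bound on the number of non-trivial summands of a given tight manifold. Theorem~\ref{thm:main}, our main result, disproves both in every odd dimension $\geq 7$. It embeds the finite sets of prime numbers, under union, into the tight contact spheres, under connected sum. Dimension~$5$ remains open.

The idea of inverting a prime number by means of a Moore space is due to Abouzaid--Seidel~\cite{AS} and Lazarev--Sylvan~\cite{LS}, for Weinstein domains. Lazarev--Sylvan--Tanaka~\cite{LST} showed that this operation is idempotent up to stabilisation and subcritical handles. These results produce fillable manifolds and do not give idempotents for the connected sum. We instead use contact $(+1)$-surgery on a link whose components bound Lagrangian discs that are disjoint only in a rational homological sense. The geometric half of the proof rests on handle slides, as in \cite{DG2,CM}, and on a variant of the looseness arguments in~\cite{CMP}. The other half is a sheaf-theoretic criterion for tightness, modelled on the description in~\cite{GPS} of the removal of a Weinstein handle as a localisation. For obstructions attached to $(+1)$-surgeries see~\cite{ALZ}.

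\section{Known results}
We list here the theorems that will be quoted. The first two concern dimension~$3$.

\begin{thm}[\cite{El,EM}]\label{thm:EM}
Let $\xi$ be a tight contact structure on $D^3$. The space of tight contact structures on $D^3$ that agree with $\xi$ to infinite order along $\partial D^3$ is weakly contractible.\qed
\end{thm}

In \cite{EM} this is stated for structures on $\R^3$ that are standard at infinity. To reduce to that case, make a given compact family agree with $\xi$ on a collar, by linear interpolation. The collar contains a parallel convex sphere with the standard characteristic foliation, and by \cite{El} this sphere bounds a Darboux ball.

\begin{lem}[{\cite{Co}, \cite[Section~3]{DG}}]\label{lem:cap}
If a closed tight contact $3$-manifold is cut along disjoint spheres, the contact structure extends to a tight one on the manifold obtained by capping off with balls.\qed
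\end{lem}

Now let the dimension be $2n+1\geq 5$. A connected Legendrian submanifold is {\bf loose} if it contains the product of a zigzag in a ball $D^3\subset J^1\R$ with the zero section of $T^*Q$, for a closed manifold $Q$. More precisely, a neighbourhood of $D^3\times Q$ embeds and meets the Legendrian in just this product~\cite[Section~2.1]{CMP}. For $Q=S^{n-1}$ we speak of a {\bf spun zigzag}.

\begin{thm}[\cite{Mu}]\label{thm:Murphy}
{\rm (i)} Every formal Legendrian embedding is formally isotopic to a $C^0$-close loose Legendrian embedding. This also holds relative to a closed subset near which the embedding is already Legendrian.

{\rm (ii)} Formally isotopic loose Legendrian embeddings are Legendrian isotopic.\qed
\end{thm}

\begin{thm}[{\cite[Theorem~1.1]{CMP}}]\label{thm:CMP}
A contact manifold is overtwisted if and only if its standard Legendrian unknot is loose.\qed
\end{thm}

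A {\bf sheaf} on a manifold $M$ will be an object $F$ of the bounded derived category of sheaves of vector spaces over a field $k$. We write $\ms(F)\subset S^*M$ for its microsupport at infinity, and $\Phi_x\subset S^*M$ for the fibre over $x$. Recall from \cite{KS} that $F$ is locally constant near $x$ if $\ms(F)$ misses $\Phi_x$. If $\ms(F)$ lies in a Legendrian submanifold, it is a union of components.

\begin{thm}[\cite{GKS}]\label{thm:GKS}
Let $\phi_t$ be a contact isotopy of $S^*M$ with $M$ closed, or the geodesic flow of $M=\R^{n+1}$. There are autoequivalences $F\mapsto F_t$ of the category of sheaves with $F_0=F$ and $\ms(F_t)=\phi_t(\ms F)$. They preserve simple sheaves, and the stalk of $F_t$ at $x$ does not change as long as $\ms(F_t)$ misses $\Phi_x$.\qed
\end{thm}

\section{The unique decomposition theorem for families}
Let $M$ be a closed, oriented $3$-manifold and $\T(M)$ its space of positive tight contact structures. For a finite system $\Sigma$ of disjoint spheres, let $M_\Sigma$ be the complement of an open tubular neighbourhood of $\Sigma$, and $\widehat M_\Sigma$ the result of capping it off. We call $\Sigma$ {\bf complete} if all components of $\widehat M_\Sigma$ are irreducible, and write $P_\Sigma$ for the union of the components other than $S^3$.

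Let $\xi_b$ be a family in $\T(M)$, with $b$ ranging over a compact polyhedron. A {\bf capping} is a family in $\T(\widehat M_\Sigma)$ that agrees with $\xi_b$ on $M_\Sigma$. We shall see that a capping exists and is unique up to homotopy. Denote its restriction to $P_\Sigma$ by $\xi_b^\Sigma$.

\begin{thm}\label{thm:families}
For any two complete systems $\Sigma,\Sigma'$ in $M$ there is an orientation-preserving diffeomorphism $h\colon P_\Sigma\to P_{\Sigma'}$ with the following property. For every family $\xi_b$ in $\T(M)$, the families $h_*\xi_b^\Sigma$ and $\xi_b^{\Sigma'}$ are homotopic in $\T(P_{\Sigma'})$.
\end{thm}

A prime decomposition gives a complete system, consisting of the spheres that define the sum and one fibre in each summand $S^2\times S^1$. The number of these summands is a topological invariant, and $S^2\times S^1$ has only one tight contact structure. So the case of a single contact structure, together with Gray stability, contains the theorem of~\cite{DG}. Even this case says more, because one diffeomorphism $h$ works up to isotopy for all contact structures.

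\begin{lem}\label{lem:fibration}
Let $D$ be a finite union of disjoint balls in a closed $3$-manifold $X$. Restriction to $X\setminus\Int D$ is a Serre fibration from $\T(X)$ onto its image, with weakly contractible fibres.
\end{lem}

\begin{proof}
An extension that is tight on each ball is isotopic rel boundary to any given tight extension, by Theorem~\ref{thm:EM} and Gray stability. So the fibres are products of the spaces in that theorem. Given a compact family in $\T(X)$ and a homotopy of its restriction, extend the homotopy of defining $1$-forms over $D$ by a continuous linear extension operator. For a short time the extended forms are contact, and they are tight by Gray stability. Thus restriction is a Serre microfibration. A Serre microfibration with weakly contractible fibres is a Serre fibration~\cite[Lemma~2.2]{We}.
\end{proof}

Together with Lemma~\ref{lem:cap}, this shows that cappings exist, and that cappings of homotopic families are homotopic.

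\begin{proof}[Proof of Theorem~\ref{thm:families}]
The assertion defines an equivalence relation on complete systems. Isotopic systems are equivalent, with $h$ induced by an ambient isotopy.

Suppose that $\Sigma$ is complete and $\Sigma'=\Sigma\sqcup S$. The sphere $S$ bounds a ball in a component $X$ of $\widehat M_\Sigma$; enlarge it to a ball $D$ by adding the tubular neighbourhood of $S$. Cutting along $S$ and capping off replaces $X$ by $X'\sqcup S^3$, and there is a diffeomorphism $X\to X'$ equal to the identity outside $D$. So $\Sigma'$ is complete, and we have found $h$. Choose a capping of $\xi_b$ for $\Sigma$, and cap that family again along $S$. This gives a capping for $\Sigma'$. Under $h$ the two cappings agree outside $D$, so they are homotopic by Lemma~\ref{lem:fibration}.

In general, make $\Sigma$ and $\Sigma'$ transverse. If they are disjoint, both are equivalent to their union. Otherwise choose an innermost disc in $\Sigma$, with boundary on a sphere $S\subset\Sigma'$. Surgery along this disc gives two spheres $S_1,S_2$, disjoint from $\Sigma'$, which together with $S$ bound a three-holed $3$-sphere. Add $S_1,S_2$ to $\Sigma'$ and delete $S$. The deletion forms a connected sum of one capped-off piece with $S^3$, so the new system is complete. It is equivalent to $\Sigma'$ by the preceding paragraph, and it meets $\Sigma$ in fewer circles. Induction finishes the proof.
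\end{proof}

\section{Idempotent contact spheres}
From now on $n\geq 3$.

\begin{thm}\label{thm:main}
For each finite set $I$ of prime numbers there is a tight contact structure $\xi_I$ on $S^{2n+1}$, homotopic to $\xi_{st}$ as an almost contact structure, with $\xi_\emptyset=\xi_{st}$ and
\[ (S^{2n+1},\xi_I)\,\#\,(S^{2n+1},\xi_J)\cong (S^{2n+1},\xi_{I\cup J}). \]
For $I\neq J$ the structures $\xi_I$ and $\xi_J$ are not contactomorphic.
\end{thm}

For $I\neq\emptyset$, then, $(S^{2n+1},\xi_I)$ is a connected sum of arbitrarily many non-trivial tight manifolds. It has either no prime decomposition, or prime decompositions of unbounded length.

This section contains the geometric preparations. The theorem is proved at the end of the next one. Links and their isotopies are always Legendrian.

\vspace{2mm}

We begin with a model for surgery. On $\R^{n+1}\times\R^{n+1}$ take the Liouville form $2v\,du+u\,dv$. Its Liouville flow preserves $\nu=|u|^2|v|$ and the directions of $u$ and $v$. The hypersurfaces $H_-=\{|u|=1\}$ and $H_+=\{|v|=1\}$ are copies of $J^1S^n$. On $H_-$ the base point is $u$ and $z=\langle u,v\rangle$; on $H_+$ the base point is $v$ and $z=2\langle u,v\rangle$. The flow identifies the complements of the two zero sections.

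{\bf $(+1)$-surgery} on a parametrised Legendrian sphere $\Lambda\subset N$ replaces a neighbourhood $\{\nu<\varepsilon\}\subset H_+$ of $\Lambda$ by $\{\nu<\varepsilon\}\subset H_-$. We denote the result by $N_\Lambda$ and the new zero section by $\Lambda'$. Thus $N_\Lambda\setminus\Lambda'=N\setminus\Lambda$, and Legendrian surgery on $\Lambda'$ gives back $N$.

An {\bf untwisted push-off} $\Lambda^0$ is the $1$-jet of a function $h$ on $\Lambda$ for which $0$ is a regular value and $\{h\geq0\}$ is isotopic to a hemisphere. Any two are isotopic in $J^1\Lambda\setminus\Lambda$. The map $(u,v)\mapsto(u+\langle u,v\rangle v,\,v)$ identifies $H_+$ with $S^*\R^{n+1}$. It takes the zero section to $\Phi_0$ and the push-off $j^1\langle\cdot,e\rangle$ to $\Phi_e$. We fix a unit vector $e$.

If $0$ is a regular value of $\rho\colon\R^n\to\R$ and $\{\rho\geq0\}$ is a ball, the {\bf saucer} $U_\rho\subset J^1\R^n$ is the standard unknot with front $z=\pm\rho^{3/2}$. A {\bf pattern} $(K,U)$ consists of a saucer $U$ and a disjoint Legendrian plane $K$ with $(J^1\R^n,K)\cong(J^1\R^n,\R^n)$. We require that it have a contact symmetry reversing the orientation of $K$.

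Let $L$ be a connected Legendrian and $Z$ a link disjoint from it. A {\bf satellite} of $L$ in the complement of $Z$ is the image of $U$ under a contact embedding of $J^1\R^n$ that misses $Z$ and pulls $L$ back to $K$. We use the same word for any sphere isotopic to such an image in the complement of $L\cup Z$. By contact dilation a satellite can be made arbitrarily small and then moved along $L$. Hence it is unique up to isotopy in the complement of $L\cup Z$. When $U$ is round and $K$ is its central fibre $\{x=0,\ z=0\}$, the satellite is called a {\bf meridian}.

\begin{lem}\label{lem:meridians}
{\rm (a)} In $N_\Lambda$, a small push-off $\Lambda^0$ is a meridian of $\Lambda'$. In particular it is a standard unknot.

{\rm (b)} A meridian of $\Lambda$ is isotopic, in the complement of $\Lambda$, to a sphere that is obtained in $N_\Lambda$ from $\Lambda'$ by inserting a spun zigzag.

Both statements hold inside arbitrarily small neighbourhoods of $\Lambda$ and $\Lambda'$.
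\end{lem}

\begin{proof}
Multiplying $\nu$ by a constant preserves the model, so sizes do not matter. We use spheres invariant under the stabiliser $O(n)$ of $e$. Such a sphere is described by a profile curve in which $u,v$ lie in a fixed plane through $e$, at angles $\varphi,\psi$ from $e$. Put $\chi=\varphi-\psi$. The $1$-jet coordinates of the profile are
\[ (\varphi,\ \nu\sin\chi,\ \nu\cos\chi)\ \text{ in }H_-,\qquad (\psi,\ \sqrt\nu\sin\chi,\ 2\sqrt\nu\cos\chi)\ \text{ in }H_+. \]
Writing either triple as $(\theta,y,z)$, the Legendrian condition is $dz=y\,d\theta$.

Here is a test for being a meridian of the zero section. Let the profile be parametrised by $[0,\pi]$, with $|\theta|<\pi/2$. Suppose that on $(0,\pi/2)$ the angle $\theta$ is positive and $y$ increases from $0$. Suppose also that reflecting the parameter in $\pi/2$ preserves $y$ and negates $\theta$ and $z$. The Legendre transform on the hemisphere turns the zero section into a fibre, and the profile into one with front $(y,z-y\theta)$. Since $d(z-y\theta)=-\theta\,dy$, this is the front of a saucer with that fibre at its centre.

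(a) The profile of $j^1\langle\cdot,e\rangle\subset H_+$ is $(-\tau,\sin\tau,\cos\tau)$. Hence $\tan\chi=2\tan\tau$, $\varphi=\chi-\tau$ and $\nu=1-\frac34\cos^2\tau$. In $H_-$ we get $y=\sqrt\nu\sin\tau$, and the test applies.

(b) Consider the Legendrian profile
\[ \psi=\sin2\chi,\qquad\varphi=\chi+\sin2\chi,\qquad\nu=\exp(2\sin^2\chi),\qquad\chi\in[0,\pi]. \]
In $H_+$ it passes the test. In $H_-$ it runs from pole to pole, with $0<\varphi<\pi$ in between, and its front has cusps exactly at $\chi=\pi/3$ and $2\pi/3$. The slope $\nu\sin\chi$ is positive between the poles, and larger on the middle branch than on the other two. The first branch lies in $z>0$ and the last in $z<0$. So the branches do not cross, and the front is a zigzag.
\end{proof}

We write $L\#X$ for the Legendrian connected sum along some framed isotropic arc, as in \cite[Section~4]{DR}. The connecting tube can be made arbitrarily thin. We use three rules.
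\begin{itemize}
\item[(C1)] An isotopy of $X$ in the complement of the other components induces an isotopy of $L\#X$, since an ambient contact isotopy carries the arc along.
\item[(C2)] As $n\geq3$, the arc can be perturbed off any compact smooth image of dimension $\leq n+2$ that misses its ends. So an isotopy of another component in the complement of $L\cup X$ may be assumed to avoid $L\#X$.
\item[(C3)] If $X$ is a standard unknot in a Darboux ball missing the other components, then $L\#X$ is isotopic to $L$ for a suitable arc.
\end{itemize}

\begin{lem}\label{lem:clasp}
Let $B=X\#m$, where $X$ is a sphere and $m$ is a meridian of $L$ in the complement of $X$ and a link $Z$. Then $L$ is loose in $N_B\setminus Z$.
\end{lem}

\begin{proof}
By (C3), replace $L$ by $L\#U'$ with $U'$ a standard unknot. By (C1), move $m$ until it is a meridian $U$ of $U'$. Now $U\cup U'$ is a Legendrian Hopf link in a Darboux ball. Its front can be drawn as two coaxial saucers, each containing one apex of the other, and shrinking either saucer makes it a meridian of the other. So we can isotope $U\cup U'$ until $U'$ is a small meridian of $U$, hence of $B=X\#U$.

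By Lemma~\ref{lem:meridians}(b), we may assume that $U'$ contains a spun zigzag in $N_B$, away from $L$ and $Z$. Slide the foot of the arc joining $L$ to $U'$ to a pole. By (C2) the arc can be made to miss the set $D^3\times S^{n-1}$ containing the zigzag. So $L\#U'$ is loose.
\end{proof}

Next we construct a pattern for each prime number $p$.

\begin{lem}\label{lem:functions}
There are compactly supported functions $f(t,x),g(t,w)\leq 0$ on $S^1\times\R$, and regular values $c_-<c_+<0$ of $f+g$ on $S^1\times\R^2$, such that the sets $X_\pm=\{f+g\leq c_\pm\}$ are compact and $H_*(X_+,X_-;\Z)\cong\Z/p$.
\end{lem}

\begin{proof}
We first construct proper functions. Let $\beta_\tau\geq0$, $\tau\in[0,1]$, be a smooth family of proper functions on $\R$, monotone on each side of $[1,p]$. Let $\beta_0$ vanish on $[1,p]$. For $\tau>0$, let $\beta_\tau$ have zeros at $1,\ldots,p$, separated by single maxima whose common height increases with $\tau$. Arrange that $\beta_1>2p$ outside the $\frac14$-neighbourhoods of the zeros. Let $a_1,a_2\colon\R\to[1,p]$ be locally constant on these neighbourhoods and outside $[1,p]$, with $a_1(i)=i$ and $a_2(i)\equiv i+1\bmod p$.

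On four consecutive arcs of $S^1$ define $(f,g)$ to be
\[ (\beta_1,\beta_\tau),\qquad(\beta_1+\theta a_1,\ \beta_1-\theta a_1),\qquad(\beta_\tau,\beta_1),\qquad(\beta_1+\theta a_2,\ \beta_1-\theta a_1). \]
Here $\tau=\tau(t)$ goes from $1$ to $0$ and back, and $\theta=\theta(t)$ goes from $0$ to $1$, to $-1$, and back to $0$.

Let $c_-$ be a regular value near $\frac12$. All components of the fibres of $X_-\to S^1$ are contractible, so $X_-$ is homotopy equivalent to the graph of these components. At the ends of the arcs there is one component for each lattice point $(i,j)\in\{1,\ldots,p\}^2$. Over the first arc those with the same $i$ merge, and over the third those with the same $j$. Over the second arc, the component $(i,j)$ is present when $\theta(i-j)\leq c_-$. It persists if $i=j$, and otherwise is absent for one interval, leaving two dead ends. Over the fourth arc, likewise, the components with $j\equiv i+1$ persist. So the graph is a circle covering $S^1$ with degree $p$, with trees attached.

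For $c_+$ large the fibres of $X_+$ retract to $[1,p]^2$, so $X_+\simeq S^1$. This gives the relative homology. Finally, subtract a large constant $C$ from $f$ and $g$, cut both off at the value $0$, and lower $c_\pm$ by $2C$.
\end{proof}

For small $\varepsilon>0$ and $\tau\in[0,1]$, consider
\[ \tau f(t,x)+\tau g(t,w)+\varepsilon(x-w)^2 \]
as a generating family on the annulus $S^1\times\R$, with fibre variable $w$. It generates an embedded Lagrangian, because $w$ can be recovered from $t$, $x$ and the momentum conjugate to $x$. For large $|x|$ the only fibrewise critical point is $w=x$, and we can cut off the term $g$ there without changing the Lagrangian. With $w-x$ as the new fibre variable, the family then extends over a plane containing the annulus. Add the sum of the squares of $n-3$ further base variables, and subtract $(c_++c_-)/2$.

We obtain generating families $G_\tau(x',w)$, $x'\in\R^{n-1}$, for an isotopy of embedded exact Lagrangians that starts from a graph. Put $G=G_1$ and $c=(c_+-c_-)/2$. Then $\pm c$ are regular values of $G$, the set $\{G\leq c\}$ is compact, and
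\begin{equation}\label{eq:torsion}
H_*(\{G\leq c\},\{G\leq-c\};\Z)\cong\Z/p.
\end{equation}
The Legendrian $K_0\subset J^1\R^{n-1}$ generated by $G$ is the image of the zero section under a strict contactomorphism, by Hamiltonian isotopy extension.

Write $J^1\R^n=J^1\R^{n-1}\times\R^2$, with last base coordinate $s$ and conjugate momentum $\sigma$. Set
\[ K=K_0\times\{s=0\},\qquad U=U_\rho,\qquad\rho=c^{2/3}\bigl(1-(|x'|^2+s^2)/R^2\bigr). \]
For large $R$, the function $\rho^{3/2}$ is $C^1$-close to $c$ on $\{G\leq c\}$, so $K\cap U=\emptyset$. The map $(s,\sigma)\mapsto(-s,-\sigma)$ is a symmetry reversing the orientation of $K$. The satellites with pattern $(K,U)$ will be called {\bf $p$-meridians}.

Straighten $K_0$ by a strict contactomorphism and apply the Legendre transform in $(s,\sigma)$. Then $K$ becomes the zero section over the base $(x',\sigma)$, and $K^\delta=K_0\times\{s=\delta\}$ becomes $j^1(-\delta\sigma)$. Let $A$ be a Legendrian sphere with a neighbourhood identified with $J^1A$. By stereographic projection we regard the pattern as lying in $J^1A$, with $K$ equal to $A$ minus a point. If $B$ is the resulting copy of $U$, we call $(A,B)$ a {\bf $p$-pair}. A link $Z$ disjoint from $B$ is {\bf harmless} if each of its components either misses $J^1A$ or lies in $\{s<0\}$.

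The next lemma is the reason for the extra variable $s$.

\begin{lem}\label{lem:split}
Let $(A,B)$ be a $p$-pair.

{\rm (a)} Inside $J^1A$, the push-off $B^0$ is a $p$-meridian of $A$ in the complement of $B$.

{\rm (b)} Let $Z$ be harmless. There is a push-off $A^0$, isotopic to an arbitrarily small one in the complement of $A\cup B\cup Z$, with the following property. In the complement of $A\cup A^0\cup Z$, the sphere $B$ is isotopic to $X\#X'$, where $X'$ is a $p$-meridian of $A^0$ in the complement of $A\cup X\cup Z$.
\end{lem}

\begin{proof}
(a) The shear $(z,\sigma)\mapsto(z+rs,\sigma+r)$ preserves $K$. Let $U^r$ be the image of $U$. The shear has contact Hamiltonian $s$, so $U^r$ is an untwisted push-off of $U$ for small $r>0$.

We claim that $U^r\cap U=\emptyset$ for all $r>0$. The points of $U$ over $(x',s)$ have $z=\omega^3$ and $\sigma=-a\omega s$, where $\omega^2=\rho$ and $a>0$ is a constant. The shear does not move the base point, so it would have to take the point $\omega$ to the point $-\omega$. This gives $-2\omega^3=rs$ and $2a\omega s=r$. Hence $\omega(\omega^2+as^2)=0$, which forces $r=0$.

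For large $r$, the sphere $U^r$ lies in a half-space $\{\sigma>\sigma_0\}$ that misses $U$. A reparametrisation of $\sigma$, equal to the identity near $U^r$, lifts to a contactomorphism of this half-space onto the whole space that preserves $K$. So $U^r$ is a $p$-meridian in the complement of $U$.

(b) Choose $\delta>0$ so small that $K^{\delta'}\cap U=\emptyset$ for $0\leq\delta'\leq\delta$. Let $A^0=j^1(\delta h)$, where $h$ is a positive multiple of $-\sigma$ on $K$ and equals $-\sigma$ on a large disc $\Delta$. The moves below take place in a compact set that does not depend on $\Delta$. We take $\Delta$ so large that $A^0$ coincides with $K^\delta$ there, and that no $j^1(\delta'h)$ meets $B\cup Z$.

Subtract from $\rho$ a growing bump function of $s$, supported in $(0,\delta)$, until the ball $\{\rho\geq0\}$ has a thin neck at $s=\delta/2$. The slices at $s=0$ and $s=\delta$ do not change, so this is an isotopy in the complement of $K\cup K^\delta\cup Z$. The result is the connected sum of saucers $X\subset\{s<\delta/2\}$ and $X'\subset\{s>\delta/2\}$.

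A reparametrisation of $s$ identifies $\{s>\delta/2\}$ with the whole space and $K^\delta$ with $K$. It takes $X'$ to a saucer defined by a function $\rho(x',0)-\kappa(s)$, whose slice at $0$ is the slice of $U$ at $\delta$. Deforming $\kappa$ gives an isotopy from this saucer to $U$ in the complement of $K$. So $X'$ is a $p$-meridian of $K^\delta$ inside $\{s>\delta/2\}$.
\end{proof}

\begin{lem}\label{lem:loose}
Let $(A_1,B_1)$ and $(A_2,B_2)$ be $p$-pairs in a connected contact manifold $N$, with disjoint neighbourhoods. Let $Z$ be a link that misses $J^1A_1$ and is harmless for the second pair. After $(+1)$-surgery on $B_1$, $A_2$ and $B_2$, the sphere $B_1'$ is loose in the complement of $A_1\cup Z$.
\end{lem}

\begin{proof}
Perform the surgery on $B_1$ first. Choose $A_2^0$ as in Lemma~\ref{lem:split}(b). After surgery on $A_2$, it is a standard unknot in a Darboux ball missing $A_1\cup B_1'\cup B_2\cup Z$, by Lemma~\ref{lem:meridians}(a). By (C1) and (C3), the sphere $A_1$ is then isotopic to $\widetilde A_1=A_1\#A_2^0$ in the complement of $B_1'\cup B_2\cup Z$. By (C2) the tube misses $A_2'$. So we may replace $A_1$ by $\widetilde A_1$ and work in $N_{B_1}$.

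By Lemma~\ref{lem:split}(b) and (C2), we can isotope $B_2$ to $X\#X'$, where $X'$ is a $p$-meridian of $\widetilde A_1$ in the complement of $X\cup A_2\cup B_1'\cup Z$. By Lemma~\ref{lem:split}(a) and (C2), the sphere $B_1^0$ is another such $p$-meridian. Hence $X'$ is isotopic to $B_1^0$, which by Lemma~\ref{lem:meridians}(a) is a meridian $m$ of $B_1'$.

By (C1) we have now isotoped $B_2$ to $X\#m$. Lemma~\ref{lem:clasp} shows that, after surgery on $B_2$, the sphere $B_1'$ is loose in the complement of $\widetilde A_1\cup A_2\cup Z$. The surgery on $A_2$ does not affect the loose chart.
\end{proof}

\section{A criterion for tightness}
Let $M=S^{n+1}$ and $V=S^*M$. For a finite set $X\subset M$, let $V_X$ be the result of $(+1)$-surgery on the fibres over $X$. A {\bf dressing} of a link $L=L_1\sqcup\ldots\sqcup L_r$ in $V$ consists of sheaves $F_i$ that vanish near $X$ and have $\ms(F_i)=L_i$. The $L_i$ need not be connected.

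\begin{lem}\label{lem:transport}
Let $L$ and $L^*$ be links in $V$ that miss the fibres over $X$ and are isotopic in $V_X$. If $L$ has a dressing $(F_i)$, then $L^*$ has a dressing $(F_i^*)$ with $\RHom(F_i^*,F_j^*)\cong\RHom(F_i,F_j)$ for all $i\neq j$.
\end{lem}

\begin{proof}
For isotopies that avoid the spheres $\Phi_x'$, $x\in X$, this follows from Theorem~\ref{thm:GKS}. A generic isotopy meets these spheres at finitely many times, each time in one point. At that point the two tangent spaces are transverse in the contact hyperplane, and the motion is transverse to the hyperplane. It suffices to treat one such crossing, say of $L_1$ with $\Phi_x'$.

After a contact isotopy preserving $\Phi_x'$, we may assume that at the moment of crossing $L_1$ coincides near $\Phi_x'$ with
\[ C=\{u=e,\ \langle v,e\rangle=0\}\subset H_-. \]
Just before and after, $L_1$ is the $1$-jet of a small function on this Legendrian. Its isotopy class in the complement of $\Phi_x'$ depends only on the sign of that function at the crossing point. So we may take the function to be $\varepsilon$ times a radial bump function that equals $1$ near the crossing point. Call the result $C_\varepsilon$. We must pass from $C_\varepsilon$ to $C_{-\varepsilon}$, where $|\varepsilon|$ is as small as we like.

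In $H_+=S^*\R^{n+1}$, with $x=0$, the Legendrian $C$ is the conormal of the open ray $\R_+e$. Choose a ball $D$ about $0$ over which there is no other part of the link. Choose the bump function so that $C_{\pm\varepsilon}=C$ outside a smaller ball $D_0$. We identify $D$ with $\R^{n+1}$ by a radial diffeomorphism that fixes $D_0$.

Where the bump function equals $1$, we have $C_\varepsilon=\{u=e,\ \langle v,e\rangle=\varepsilon\}$. In $H_+$ this is the $1$-jet of
\[ \ell(h)=2\sgn(\varepsilon)\sqrt{\varepsilon h},\qquad h=\langle v,e\rangle,\quad \varepsilon h>0. \]
Elsewhere $C_\varepsilon$ is $C^\infty$-close to $C$. The front of $C_\varepsilon$ lies close to the ray and in the half-space $\langle\cdot,e\rangle>0$. Hence a sheaf on $D$ with microsupport in $C_\varepsilon$ vanishes near $0$ if and only if it vanishes far from the ray.

Apply the geodesic flow for time $-\sgn(\varepsilon)$, which subtracts $\sgn(\varepsilon)$ from $\ell$. The principal radii of curvature of the front of $j^1\ell$ are $\ell-h\ell'$ and $\ell-h\ell'+(1-h^2)\ell''$. Both are $<1$ for $\varepsilon>0$, and both are $>-1$ for $\varepsilon<0$. So this part of the front becomes a smooth, strictly convex cap. The rest becomes close to the unit cylinder about the ray. The new front is therefore a smooth hypersurface bounding a half-infinite solid cylinder. A sheaf with microsupport in its conormal lift that vanishes outside is a constant sheaf on the open or the closed cylinder, according to the coorientation.

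By Theorem~\ref{thm:GKS}, the sheaves on $D$ that have microsupport in $C_{\pm\varepsilon}$ and vanish near $0$ are thus exactly the sheaves $W\otimes\mathcal G_\pm$. Here $W$ is a complex of vector spaces and $\mathcal G_\pm$ is a fixed simple sheaf. Outside $D_0$, both $\mathcal G_+$ and $\mathcal G_-$ are constant of rank one on the ray and zero elsewhere. After a shift they agree there.

Write $F_1|_D=W\otimes\mathcal G_+$, and define $F_1^*$ by replacing this with $W\otimes\mathcal G_-$. The other sheaves $F_j$ are locally constant on $D$, hence zero on $D$. So none of the complexes $\RHom$ in question changes.
\end{proof}

Fix $x_0\in M$ and put $N_0=V_{\{x_0\}}$. Then $J^1\R^n\subset S^*\R^{n+1}=V\setminus\Phi_{x_0}\subset N_0$. From now on dressings vanish near $x_0$, and links in $N_0$ are perturbed to miss $\Phi_{x_0}'$.

\begin{lem}\label{lem:criterion}
Let $\Lambda_1,\ldots,\Lambda_r$ be disjoint spheres in $N_0$, each a standard unknot, and let $L$ be a link in their complement. Suppose that there is a dressing $(E_1,\ldots,E_r,F)$ of $(\Lambda_1,\ldots,\Lambda_r,L)$ with
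\[ \RHom(E_i,E_j)=0\ \text{ for }i<j,\qquad\RHom(E_i,F)=0\ \text{ for all }i. \]
Then, after $(+1)$-surgery on the $\Lambda_i$, no component of $L$ is loose in the complement of the other components of $L$.
\end{lem}

\begin{proof}
Call a configuration good if it has such a dressing. By Lemma~\ref{lem:transport}, goodness is invariant under isotopy of the whole configuration in $N_0$.

For $x$ near $x_0$, the fibre $\Phi_x$ is an untwisted push-off of $\Phi_{x_0}$, hence a standard unknot in $N_0$ by Lemma~\ref{lem:meridians}(a). Given $i$, we may therefore assume that $\Lambda_i=\Phi_x$. Then $E_i$ is a non-zero complex supported at $x$. Any other sheaf $F'$ of the dressing is locally constant near $x$, and so
\begin{equation}\label{eq:stalk}
\RHom(E_i,F')=0\iff F'=0\text{ near }x\iff\RHom(F',E_i)=0.
\end{equation}
Thus all the other sheaves vanish near $x$. Apply Lemma~\ref{lem:transport} with $X=\{x_0,x\}$. It shows that goodness is preserved by isotopies of $L$ in $(N_0)_{\Lambda_i}$ that avoid the other $\Lambda_j$. A generic isotopy of $L$ in the fully surgered manifold is a concatenation of such isotopies, so it preserves goodness as well.

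Suppose that a component of $L$ is loose in the complement of the others. In general position, there is a small box in $M$ in which the front of the whole configuration is one smooth sheet of this component. Insert a spun zigzag into the sheet. Next to it, make a second local modification that restores the formal class, using Theorem~\ref{thm:Murphy}(i). By Theorem~\ref{thm:Murphy}(ii), the new link $L^*$ is isotopic to $L$ in the surgered manifold. So $L^*=\ms(F^*)$ for some sheaf $F^*$.

A line crossing the three sheets of the zigzag gives maps of stalks $W_0\to W_1\to W_2\to W_3$. By going round the two cusps one sees that $W_0\to W_2$ and $W_1\to W_3$ are isomorphisms. Hence all three maps are isomorphisms, and the three sheets do not belong to $\ms(F^*)$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:link}
There are standard unknots $A,B\subset J^1\R^n$, with $B$ a $p$-meridian of $A$, which over every field $k$ have a compactly supported dressing $(E_A,E_B)$ such that $\RHom(E_B,E_A)\neq0$ if and only if $k$ has characteristic $p$.
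\end{lem}

\begin{proof}
Let $B=U$, and let $E_B$ be the constant sheaf on $\{-\rho^{3/2}\leq z<\rho^{3/2}\}$. The family $\widetilde G=G+\lambda s^2$ generates the image of $K$ under the contactomorphism
\[ (s,\sigma,z)\mapsto\bigl(s+\sigma/(2\lambda),\ \sigma,\ z+\sigma^2/(4\lambda)\bigr). \]
For large $\lambda$ this map is close to the identity near $U$, so $B$ is a $p$-meridian of that image.

Take a large saucer whose lower sheet, over a large cube, is generated by $G_0+\lambda s^2$, and whose upper sheet is very high there. Replace the lower sheet by the one generated by $G_\tau+\lambda s^2$. Here $\tau$ is a cut-off function of $s$ and of the $n-3$ additional base variables, equal to $1$ on a large set. The result is a standard unknot $A$ that has $B$ as a $p$-meridian. Modify the sheaf of the saucer in the same way. This gives a sheaf $E_A$ with microsupport $A$, which near the support of $E_B$ is the direct image of the constant sheaf on $\{\widetilde G\leq z\}$ under the projection forgetting $w$.

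Put $\rho_+=\max(\rho,0)$. The sheaf $E_B$ is the cone of the map between the constant sheaves on the open sets $\{z<-\rho_+^{3/2}\}$ and $\{z<\rho_+^{3/2}\}$. Therefore $\RHom(E_B,E_A)$ has cohomology
\[ H^*\bigl(\{\widetilde G<\rho_+^{3/2}\},\{\widetilde G<-\rho_+^{3/2}\};k\bigr). \]
For large $\lambda$ this pair retracts to its slice $s=0$. By the choice of $R$, the slice is homotopy equivalent to the pair in \eqref{eq:torsion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) {\it Construction.} Let $N$ be obtained from the standard sphere by Legendrian surgery on the standard unknot, and let $A$ be the belt sphere. Then $N_A$ is the standard sphere. Complete $A$ to a $p$-pair $(A,B)$, and let $T_p$ be the result of $(+1)$-surgery on $A\cup B$. Legendrian surgery on $B'\subset T_p$ gives the standard sphere.

Take a small meridian of $B$ in $\{s<0\}$. By Lemma~\ref{lem:meridians}(b) it is smoothly isotopic to $B'$ in $T_p$. By Theorem~\ref{thm:Murphy}(i) there is a loose sphere $\widehat B$, close to this meridian and hence harmless, that is formally isotopic to $B'$. Let $S_p$ be the result of Legendrian surgery on $\widehat B\subset T_p$. Since $\widehat B$ and $B'$ are formally isotopic, $S_p$ is diffeomorphic to $S^{2n+1}$ with its standard almost contact structure. Define $S_I=(S^{2n+1},\xi_I)$ to be the connected sum of the $S_p$, $p\in I$.

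\vspace{1mm}

(ii) {\it Absorption.} Suppose that $Y$ is obtained by $(+1)$-surgery on a $p$-pair, followed by surgeries on a harmless link. By Lemma~\ref{lem:loose}, the sphere $B'$ is loose in $Y\#T_p$. By Theorem~\ref{thm:Murphy}(ii) it is isotopic there to $\widehat B$. Comparing the two Legendrian surgeries gives
\begin{equation}\label{eq:absorb}
Y\cong Y\#S_p.
\end{equation}
The manifold $S_p$ is itself such a $Y$. Hence $S_p\#S_p\cong S_p$, and so $S_I\#S_J\cong S_{I\cup J}$.

\vspace{1mm}

(iii) {\it Tightness.} For each $p\in I$ place a copy of the link of Lemma~\ref{lem:link} in $J^1\R^n\subset N_0$, with the copies far apart. Let $Y_I$ be the result of $(+1)$-surgery on all their components. Over any field whose characteristic is not in $I$, the sheaves of these components satisfy the first condition of Lemma~\ref{lem:criterion}, provided each $B$ is listed before its $A$. Let $L$ be a distant saucer with its sheaf. The lemma shows that the standard unknot in $Y_I$ is not loose. So $Y_I$ is tight by Theorem~\ref{thm:CMP}.

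By \eqref{eq:absorb} we have $Y_I\cong Y_I\#S_I$. An overtwisted disc in $S_I$ would survive in this sum, so $S_I$ is tight.

\vspace{1mm}

(iv) {\it Distinctness.} Suppose that $S_I\cong S_J$ and that there is a prime $q\in J\setminus I$. Then $Y_I\cong Y_I\#S_J$, and hence $Y_I\cong Y_I\#S_q$ by (ii). Place the link $A\cup B$ of Lemma~\ref{lem:link} for the prime $q$ in $J^1\R^n$, far from the other links, and perform $(+1)$-surgery on $B$. The link lies in a Darboux ball of $Y_I\cong Y_I\#S_q$, and all Darboux balls are isotopic. So Lemma~\ref{lem:loose} shows that $B'$ is loose in $(Y_I)_B\setminus A$.

Now work over $k=\Z/q$. By Lemma~\ref{lem:transport} we may move the whole configuration in $N_0$ so that $B=\Phi_x$. Since $\RHom(E_B,E_A)\neq0$, the equivalence \eqref{eq:stalk} shows that $E_A$ is locally constant and non-zero near $x$. It also shows that the sheaves $E_j$ of the surgery link of $Y_I$ vanish near $x$.

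Let $F$ be the restriction of $E_A$ to the complement of a small round open ball about $x$, extended by zero. Then $\ms(F)=A\cup B^+$, where $B^+$ is a conormal lift of the boundary of that ball. The sphere $B^+$ is the $1$-jet of a constant function both in $H_+$ and in $H_-$, so it is isotopic to $B'$ in $(Y_I)_B\setminus A$. Moreover, $\RHom(E_B,F)=0$ and $\RHom(E_j,F)=\RHom(E_j,E_A)=0$. By Lemma~\ref{lem:criterion}, the sphere $B'$ is not loose in $(Y_I)_B\setminus A$. This contradiction completes the proof.
\end{proof}

\begin{rem}
Kneser finiteness for tight contact manifolds thus holds in dimension $3$ and fails in all odd dimensions $\geq7$. The argument does not reach dimension~$5$: the pattern uses two base variables to produce torsion, and a third for Lemma~\ref{lem:split}. We also do not know which of the two alternatives stated after Theorem~\ref{thm:main} occurs, that is, whether $S_p$ has any prime decomposition.
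\end{rem}

\end{document}
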